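\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cN}{\mathcal N}
\newcommand{\DD}{\mathbb D}\newcommand{\one}{\mathbf 1}
\newcommand{\om}{\omega}\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}\newcommand{\spec}{\operatorname{spec}}
\newcommand{\rIm}{\operatorname{Im}}\newcommand{\rRe}{\operatorname{Re}}

\begin{document}
\title{Resonances and Poles of the Scattering Matrix\\ in the Standard Model of Non-relativistic QED}
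\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, below the ionization threshold, the multi-photon scattering matrix of non-relativistic QED continues analytically to the second Riemann sheet. Its poles there coincide, including multiplicities, with the resonance poles of the complex dilated Hamiltonian. There is no infrared cut-off and the coupling constant is arbitrary. The proof rests on a causal factorization which expresses the photon field through the incoming field.
\end{abstract}

\section{Introduction}\label{s1}

\textbf{Problem and outline of the results}. The resonances of an atom coupled to the quantized electromagnetic field are defined in two ways. In spectral theory they are complex eigenvalues of a dilated Hamiltonian. In physics they are poles of the scattering matrix on the second sheet. Resonances in the first sense were constructed at small coupling by Bach, Fr\"ohlich and Sigal \cite{BFS1} for confined electrons, and by Sigal \cite{S} for the standard model (see also \cite{BBP}). They were related to poles of the resolvent in \cite{S,AFFS}. In \cite{S}, connecting them with poles of the scattering matrix is singled out as the next important problem.

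We solve this problem below the ionization threshold. We show that the amplitudes for any numbers of incoming and outgoing photons continue in the total energy to the resolvent set of the dilated Hamiltonian. Conversely, no resonance is invisible: every non-real pole of the dilated resolvent is a pole of some amplitude, and the ranks agree.

For quantum mechanical and classical wave scattering, results of this kind go back to \cite{LP,Hag}, among others. In QED, Bach, Fr\"ohlich and Pizzo \cite{BFP} gave an asymptotic expansion of the Rayleigh amplitudes. The closest results are those of Ballesteros, Deckert and H\"anle \cite{BDH1,BDH2} for the spin-boson model and of Hasler \cite{Ha} for the standard model. They express the \emph{one-photon} amplitude at real energies through the resolvent, and \cite{BDH1} extracts a Lorentzian in leading order at small coupling. To our knowledge, neither the continuation of the multi-photon amplitudes nor the converse statement was known for either model.

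\textbf{Standard model}. We consider $N$ spinless electrons with the Hamiltonian
\[
H^{SM}=\sum_{j=1}^N\tfrac12\big(-i\nabla_{x_j}+gA(x_j)\big)^2+V(x)+H_f,\qquad
A(y)=\phi\big(\chi(\om)\om^{-1/2}e(k)e^{-ik\cdot y}\big),
\]
on $\cH=\cH_p\otimes\cF$. Here $\cH_p$ is $L^2(\mathbb R^{3N})$ or one of its permutation symmetry subspaces. The space $\cF$ is the photon Fock space, with vacuum $\Omega$, number operator $N_f$ and energy $H_f=d\Gamma(\om)$, $\om=|k|$. The variable $k$ includes the polarization, $e(k)$ is a real polarization vector, homogeneous of degree zero, and $\phi(f)=a(f)+a^*(f)$. The coupling constant $g$ is any real number. We assume:
\begin{itemize}
\item[(V)] $V$ is real, respects the symmetry of $\cH_p$, and is $\Delta$-bounded with relative bound zero.
\item[(DA)] The function $\theta\mapsto V(e^\theta x)(1-\Delta)^{-1}$ is holomorphic near $\theta=0$. The cut-off $\chi$ is real on $\mathbb R_+$, and it is holomorphic, bounded and rapidly decreasing in a sector around $\mathbb R_+$.
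\end{itemize}
An example is a Coulomb atom with a Gaussian cut-off. Let $E_0=\inf\spec H^{SM}$. The ionization threshold $\Sigma$ is the limit, as $x_0\to\infty$, of the infimum of the energy over normalized states supported in $|x|>x_0$ (see \cite{Gr}, and \cite{LL} for the inequality $E_0<\Sigma$). We fix $E_0<\nu<\nu'<\Sigma$ and put
\[
Z=\{z:\ E_0-1<\rRe z<\nu,\ |\rIm z|<1\},\qquad Z^\pm=Z\cap\{\pm\rIm z>0\}.
\]

\textbf{Resonances}. As in \cite{S}, we first apply a generalized Pauli--Fierz transformation,
\begin{equation}\label{gauge}
H=e^{i\phi(\ell_x)}H^{SM}e^{-i\phi(\ell_x)},\qquad
\ell_x(k)=g\chi(\om)\om^{-1/2}\sum_j e(k)\cdot x_j\,e^{-\om^2x_j^2}.
\end{equation}
Let $U_\theta=U_{p\theta}\otimes U_{f\theta}$ be the unitary group of the dilations $x\to e^\theta x$, $k\to e^{-\theta}k$. The family $H_\theta=U_\theta HU_\theta^{-1}$ is holomorphic near $\theta=0$. We write $\vt=\rIm\theta$, $R(z)=(H-z)^{-1}$ and $R_\theta(z)=(H_\theta-z)^{-1}$. The \emph{resonances} are the non-real eigenvalues of $H_\theta$ for $\vt>0$.

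Our gauge function is cut off at $|x|\sim\om^{-1}$, and that of \cite{S} at $|x|\sim\om^{-1/2}$. By the Combes argument, both deformations continue the same matrix elements of $(H^{SM}-z)^{-1}$ between dilation analytic vectors with finitely many photons.

\textbf{Scattering matrix}. Let $\cH_b$ be the closed span of the eigenvectors of $H$ with eigenvalues below $\Sigma$. On $\cH_b\otimes\cF$ let $H_{as}=H\otimes\one+\one\otimes H_f$. With $f_t=e^{-it\om}f$, the wave operators are the isometries defined by
\begin{equation}\label{wave}
W_\pm\big(u\otimes a^*(f_1)\cdots a^*(f_n)\Omega\big)=\lim_{t\to\pm\infty}e^{itH}a^*(f_{1,t})\cdots a^*(f_{n,t})e^{-itH}u .
\end{equation}
The scattering operator $S=W_+^*W_-$ commutes with $H_{as}$ and is not affected by \eqref{gauge}; see the Supplement. For vectors $\Psi,\Phi$ with at least one photon, the matrix elements of the scattering matrix at total energy $E$ are
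\[
s_{\Psi,\Phi}(E)=\la\Psi(E),S(E)\Phi(E)\ra:=\frac d{dE}\la\Psi,\one(H_{as}\le E)S\Phi\ra .
\]

To continue them in $E$ we need analytic wave packets. Let $\DD_r=\{|\theta|\le r,\ \vt\ge0\}$. We call a function on $\DD_r$ \emph{regular} if it is continuous, and holomorphic in the interior. Let $\cA^-$ be the linear span of the $n$-photon wave functions $\Phi$, $n\ge1$, for which the functions
\[
\theta\mapsto\one(H_{as}\le\nu')\,\Phi(e^{-\theta}k_1,\dots,e^{-\theta}k_m,k_{m+1},\dots,k_n),\qquad 1\le m\le n,
\]
extend from $[-r,r]$ to regular $L^2$-valued functions on $\DD_r$. Define $\cA^+$ in the same way with the lower half-disc. Both classes contain all vectors $u\otimes a^*(f_1)\cdots a^*(f_n)\Omega$ with dilation analytic $f_j$. The condition with $m=n$ makes $\Phi(E)$ holomorphic in a sector below the real axis in each channel. So the packets bring no poles of their own.

\textbf{Main results}. We assume (V) and (DA) throughout.

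\begin{theorem}\label{T1}
For every $g\in\mathbb R$ there are $0<\vt_0<r$ such that the following holds for $\theta=i\vt$, $0<\vt\le\vt_0$.

(i) The spectrum of $H_\theta$ does not meet $Z^+$, and it contains only finitely many real points of $Z$.

(ii) There are linear maps $\Phi\mapsto y^-_\Phi$ on $\cA^-$ and $\Psi\mapsto y^+_\Psi$ on $\cA^+$, with values in the holomorphic functions from $Z$ to $\cH$, with the following property. The amplitude $s_{\Psi,\Phi}(E)$ is, for almost every $E\in(E_0,\nu)$, the boundary value of a holomorphic function on $Z^-\setminus\spec H_\theta$, and
\begin{equation}\label{main}
2\pi i\,s_{\Psi,\Phi}(z)=\big\la y^+_\Psi(\bar z),(H_\theta-z)^{-1}y^-_\Phi(z)\big\ra+b_{\Psi,\Phi}(z),
\end{equation}
where $b_{\Psi,\Phi}$ is holomorphic in all of $Z^-$.

(iii) For every $z\in Z^-$ the subspaces
\[
\{y^-_\Phi(z):\Phi\in\cA^-\}+\Ran(H_\theta-z),\qquad\{y^+_\Psi(\bar z):\Psi\in\cA^+\}+\Ran(H_\theta-z)^*
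\]
are dense in $\cH$.
\end{theorem}

By (ii), the scattering matrix is singular only on the spectrum of $H_\theta$. By (iii), no cancellation can remove a pole from \eqref{main}. The next theorem makes this precise.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, let $z_j\notin\spec H_\theta$ and $z_j\to\epsilon\in Z^-$.

(i) Suppose that $c_jR_\theta(z_j)\to T$ weakly, where $c_j\to0$. Then
\[
2\pi i\,c_j\,s_{\Psi,\Phi}(z_j)\to\la y^+_\Psi(\bar\epsilon),Ty^-_\Phi(\epsilon)\ra,
\]
and this sesquilinear form on $\cA^+\times\cA^-$ has the same rank as $T$.

(ii) If $\|R_\theta(z_j)\|\le C|z_j-\epsilon|^{-1}$, then the residue $\lim_j(\epsilon-z_j)s_{\Psi,\Phi}(z_j)$ exists and has rank $\dim\ker(H_\theta-\epsilon)$.
\end{theorem}

For the resonances born from atomic levels we verify the bound in (ii). Let $H_p=-\frac12\Delta+V$.

\begin{theorem}\label{T3}
Let $\nu'<\inf\spec_{ess}H_p$. Then $r$ and $\vt_0$ can be chosen independently of small $g$. Let $e<\nu$ be an eigenvalue of $H_p$ of multiplicity $d$. Assume that $d=1$, or that $V$ is rotation invariant and the eigenspace is irreducible under rotations. For fixed $\vt\le\vt_0$ and small $g$, the operator $H_\theta$ has an eigenvalue $\epsilon=e+O(g)$ of multiplicity $d$. Either $\epsilon$ is an eigenvalue of $H^{SM}$, or $\rIm\epsilon<0$ and $\epsilon$ is a simple pole of the scattering matrix, with a residue of rank $d$.
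\end{theorem}

\textit{Discussion}.

(i) Since photons are massless, a resonance is the tip of a cut. Poles are therefore understood as limits, as in \cite{S,AFFS}. The choice $c_j=(z_j-\epsilon)^p$ in Theorem \ref{T2} covers poles of any order.

(ii) For a simple resonance with right and left eigenvectors $\psi,\tilde\psi$, the residue is proportional to $\la y^+_\Psi(\bar\epsilon),\psi\ra\la\tilde\psi,y^-_\Phi(\epsilon)\ra$. This is the Breit--Wigner factorization into a decay amplitude and a formation amplitude. By Theorem \ref{T1}(iii), neither amplitude vanishes identically for \emph{any} resonance eigenvector, whatever the behaviour of the resolvent near it.

(iii) Multi-photon amplitudes are needed for the converse. If the ground state and the resonance state are both rotation invariant, then conservation of angular momentum forbids a one-photon residue.

(iv) The Fermi Golden Rule condition excludes the first alternative in Theorem \ref{T3} for excited levels \cite{BFS2}. The ground state and the other real eigenvalues are channel thresholds. They are not poles, because $\|S(E)\|\le1$.

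(v) The angle $\vt_0$ depends on $g$. At large coupling we say nothing about resonances which only larger angles uncover. We do not treat spin or energies above $\Sigma$.

\textbf{Infrared problem}. Each energy shell contains states with arbitrarily many photons. The amplitudes contain disconnected terms and are singular in every partial energy, so there is no compact Lippmann--Schwinger equation to continue. The converse statement has a further difficulty: a resonance might belong to states which are not scattering states at all. Asymptotic completeness excludes this. It was proved for massive or infrared cut-off fields \cite{DG,FGS2} and for the weakly coupled spin-boson model \cite{DGK}. For the standard model, \cite{FS} proves it assuming a bound on the photon number. We need it without such an assumption, and we prove it along the way.

\textbf{Approach}. The present field depends only on the radiation which arrived in the past. We express this by writing products of annihilation operators through the incoming annihilation operators. The coefficients are holomorphic for frequencies in the lower half-plane. This use of causality is in the spirit of Lax and Phillips \cite{LP} and of the Yang--Feldman equations. At complex frequencies the coefficients can be estimated using only the self-adjointness of $H$ and the localization of the electrons. After summation over time orderings, the estimates are summable in the photon number for every $g$. It follows that analytic scattering states and dilation analytic vectors can be converted into each other, up to high-energy errors. A theorem on separate analyticity removes these errors.

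\textbf{Organization of the paper}. Section \ref{s2} collects estimates on $H_\theta$. Section \ref{s3} proves the causal factorization. Sections \ref{s4} and \ref{s5} derive two auxiliary results: resolvent bounds on and above the real axis, and completeness. Section \ref{s6} constructs the vectors $y^\pm$, and Section \ref{s7} proves the main theorems. Appendix A contains two lemmas on analytic functions, and Appendix B the resolvent bound for Theorem \ref{T3}. The Supplement recalls the asymptotic fields.

\section{The Transformed Hamiltonian and its Complex Deformation}\label{s2}

For an index set $I$ with $n$ elements we write
\[
k_I=(k_j)_{j\in I},\quad a(k_I)=\prod_{j\in I}a(k_j),\quad\om_I=\sum_{j\in I}\om_j,\quad\pi_I=\prod_{j\in I}\om_j,\quad\Delta_n=\{\om_I\le\Lambda\},
\]
where $\Lambda$ is fixed in Lemma \ref{ell}. Constants $C$ never depend on $n$. We use the elementary bounds
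\begin{equation}\label{simplex}
\int_{\Delta_n}\pi_I^{-p}dk_I\le\frac{C^n}{n!^{3-p}}\ \ (p=0,1,2),\qquad\sup_{\Delta_n}\pi_I\le\frac{C^n}{n!},\qquad\int\pi_I\|a(k_I)\psi\|^2dk_I\le\|H_f^{n/2}\psi\|^2 .
\end{equation}
For a function or distribution $X(k_I)$ we put $X^\theta(k_I)=e^{-3n\theta/2}X(e^{-\theta}k_I)$. The same symbol denotes its continuation to complex $\theta$.

Both $\ell_x$ and its scalar product with the coupling function of $A(x_j)$ are real. Therefore
\[
H=\tfrac12v^2+\phi(\tilde G_x)+V(x)+\|\om^{1/2}\ell_x\|^2+H_f,\qquad v=-i\nabla_x+\phi(G_x),
\]
with $G_{x,j}=g\chi\om^{-1/2}e(k)e^{-ik\cdot x_j}-\nabla_{x_j}\ell_x$ and $\tilde G_x=-i\om\ell_x$. For $\om$ in a small sector around $\mathbb R_+$,
\begin{equation}\label{G}
\begin{split}
|G_x|+|\tilde G_x|&\le C|g\chi(\om)||\om|^{-1/2}\min(1,|\om||x|)\,e^{|\rIm\om||x|},\\
|\nabla_xG_x|&\le C|g\chi(\om)||\om|^{1/2}e^{|\rIm\om||x|}.
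\end{split}
\end{equation}
The canonical commutation relations give the pull-through formula
\begin{equation}\label{pull}
a(k_I)H=(H+\om_I)a(k_I)+\sum_{B\subset I}J_B\,a(k_{I\setminus B}).
\end{equation}
Here and below $B$ has one or two elements, and
\[
J_{\{j\}}=\tfrac12\big(G_x(k_j)\cdot v+v\cdot G_x(k_j)\big)+\tilde G_x(k_j),\qquad J_{\{i,j\}}=G_x(k_i)\cdot G_x(k_j).
\]

Let $H_0=1-\Delta+H_f$. Let $\cH^1$ be its form domain, which is also the form domain of $H$, and let $\cH^{-1}$ be the dual. Put $\cH^s_\beta=e^{-\beta\la x\ra}\cH^s$ and $\cH_\beta=\cH^0_\beta$. The dilation leaves $k\cdot x_j$ and $\om|x_j|$ invariant. Hence the coupling functions of $H_\theta$ obey \eqref{G} without the exponential. It follows that $H_\theta:\cH^1\to\cH^{-1}$ is holomorphic in $\theta$.

Let $H^\kappa_\theta$ be obtained from $H_\theta$ by restricting $G,\tilde G$ to $\om>\kappa$. The usual $H_f^{1/2}$-bounds for field operators give, for $\kappa\le1$ and $\beta>0$,
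\begin{equation}\label{soft}
\|H_\theta-H^\kappa_\theta\|_{\cH^1\to\cH^{-1}}\le C\kappa^{1/2},\qquad
\|H_\theta-H^\kappa_\theta\|_{\cH^1_\beta\to\cH^{-1}}+\|H_\theta-H^\kappa_\theta\|_{\cH^1\to\cH^{-1}_{-\beta}}\le C\kappa^{3/2}.
\end{equation}

Fix $\nu'<\lambda<\lambda'<\Sigma$. Let $P_E=\one(H\le E)$ and $P=P_\lambda$.

\begin{lemma}\label{ell}
There are $\mu,c>0$, $\Lambda>\lambda-E_0$ and a finite rank spectral projection $Q_p$ of $-\Delta+x^2$ such that, with $Q^s=Q_p\otimes\one(H_f+s\le\Lambda)$,
\[
H+s+\mu Q^s-\lambda'\ge cH_0\qquad\text{for all }s\ge0 .
\]
\end{lemma}
\begin{proof}
Let $j=\one(|x|\le x_0)$. By the IMS formula and the definition of $\Sigma$, $H+Cj\ge\lambda''$ for some $\lambda''>\lambda'$ and large $C,x_0$. A convex combination with $H\ge C^{-1}H_0-C$ gives $H-\lambda'\ge3cH_0-Cj$ for some $c>0$. For $Q'=Q^{\Lambda/2}$,
\[
\la\psi,j\psi\ra\le\|\psi\|\|Q'\psi\|+\|(1-Q')jH_0^{-1/2}\|\,\la\psi,H_0\psi\ra .
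\]
The last operator norm tends to zero as $Q_p\to\one$ and $\Lambda\to\infty$. Hence $Cj\le2cH_0+\mu Q'$ for suitable $Q_p,\Lambda,\mu$. This proves the claim for $s\le\Lambda/2$. For $s>\Lambda/2$ it holds once $\Lambda$ is large.
\end{proof}

Put $Q=Q^0$. By the Lax--Milgram theorem there are $\beta_0,\theta_1>0$ such that the operators
\begin{equation}\label{K}
(H_\theta+e^{-\theta}s+\mu Q^s-z)^{-1}:\ \cH^{-1}_\beta\to\cH^1_\beta
\end{equation}
are uniformly bounded for $|\theta|\le\theta_1$, $|\beta|\le\beta_0$, $\rRe z\le\lambda'$ and $0\le s\le\Lambda$. They are holomorphic in $\theta$ and $z$. We decrease $\theta_1$ so that $\Lambda\theta_1$ is small compared with $\beta_0$, $\nu'-\nu$ and $\lambda-\nu'$, and we set $r=\theta_1/4$. We denote the operator \eqref{K} with $s=0$ by $K=K_\theta(z)$. Wherever $R_\theta$ exists,
\begin{equation}\label{RK}
R_\theta=K+\mu R_\theta QK=K+\mu KQK+\mu^2K\,QR_\theta Q\,K .
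\end{equation}

For an operator function $f$ on an interval, let $\|f\|_W$ be the infimum of $\int\|\hat f(t)\|dt$ over all representations $f(E)=\int e^{itE}\hat f(t)dt$ on that interval. This norm is submultiplicative and invariant under translations. It bounds $\int f(E)dP_E=\int\hat f(t)e^{itH}P\,dt$, where $E$ runs over $[E_0,\lambda]$, and likewise $\int dP_Ef(E)$. On a bounded subinterval of $(-\infty,\lambda]$ the smooth function $K_0(\cdot+iy)$ has finite norm, uniformly in $y$. In the operator norm of $\cH$, unitarity of $e^{-itH}$ gives $\|R(\cdot+iy)\|_W\le|y|^{-1}$. So \eqref{RK} yields
\begin{equation}\label{Wiener}
\|R(\cdot+iy)\|_W\le C(1+|y|^{-1})\quad\text{for operators }\cH^{-1}_\beta\to\cH^1_\beta,\quad|\beta|\le\beta_0 .
\end{equation}
The corresponding pointwise bound holds for all $\rRe z\le\lambda$. Finally, $P=\int\mu K_0(E)Q\,dP_E$ maps $\cH$ into $\cH^1_{\beta_0}$. This is the exponential decay of \cite{Gr}.

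\section{Causal Factorization}\label{s3}

Let $I'$ and $I$ be disjoint sets, labelling emitted and absorbed photons. Define
\begin{equation}\label{chain}
w(z;k_{I'},k_I)=\sum(-1)^lR(z-\tau_l)J_{B_l}R(z-\tau_{l-1})\cdots J_{B_1}R(z-\tau_0).
\end{equation}
The sum runs over the ordered partitions $(B_1,\dots,B_l)$ of $I'\cup I$ into blocks of size one or two. The coupling functions of the absorbed photons are complex conjugated. The number $\tau_j$ is the energy of the photons present after step $j$, namely those already emitted and those not yet absorbed.

We need two variants in which all the photons, now labelled by $I$, are emitted. Let $T_I(E)$ be the sum \eqref{chain} with $z=E$ and the rightmost resolvent omitted. Let $\tilde T_I(E)$ be the sum with $z=E+\om_I$ and the leftmost resolvent omitted. Put $T_\emptyset=\tilde T_\emptyset=\one$. For $\vt>0$ define
\[
\cT^\theta_I=\int_{E\le\lambda}T^\theta_I(E)\,dP_E,\qquad\tilde\cT^\theta_I=\int_{E\le E_1}dP_E\,\tilde T^\theta_I(E),
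\]
where $E_1$ is any number with $E_1+|e^{-\theta}|\om_I\le\lambda$. Only the photon momenta are dilated here. The resolvents are those of the self-adjoint operator $H$.

\begin{lemma}\label{master}
Let $\theta\in\DD_{\theta_1}$, $\om_I,\om_{I'}\le2\Lambda$, $\rRe z\le\lambda$ and $y=\min(1,\rIm z)>0$. Let $n$ be the total number of photons involved. Then
\begin{align}
\|w^\theta(z;k_{I'},k_I)\|_{\cH_{\beta_0}\to\cH}&\le y^{-1}C^{n+1}n!\,(y+\vt)^{-n}\pi_{I'\cup I}^{-1/2},\label{wb}\\
\|\cT_I^\theta\|+\|(\tilde\cT_I^\theta)^*\|&\le C^{n+1}n!\,\vt^{-n}\pi_I^{-1/2},\label{Tb}
\end{align}
where the norms in \eqref{Tb} are from $\cH$ to $\cH^1_{\beta_0/2}$. The right side of \eqref{Tb} has $L^2(\Delta_n)$ norm at most $C^{n+1}\vt^{-n}$.
\end{lemma}
\begin{proof}
At one end of each chain the weight $\beta_0$ is available. We let photon $j$ use up the amount $|\rIm e^{-\theta}|\om_j+\beta_0/(4n)$ of it. The total is at most $\beta_0/2$. By \eqref{G}, each photon then contributes a factor $Cn\om_j^{1/2}$ to the norms of the vertices. Together they give $C^nn!\,\pi^{1/2}$, where $\pi$ is the product of all the frequencies.

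The $j$-th resolvent in $w^\theta$ is bounded by $C(y+\vt\tau_j)^{-1}$. These numbers are bounded below. At the cost of $C^n$ we may therefore split every block of size two and sum over orderings of the photons only. That sum is a time-ordered integral, in which $s$ is the time during which a photon is present:
\[
\sum_{\rm orderings}\ \prod_{j=0}^n\frac1{y+\vt\tau_j}=\int_0^\infty dt\,e^{-yt}\prod_j\int_0^te^{-\vt\om_js}ds\le y^{-1}\min\big(\vt^{-n}\pi^{-1},\ n!\,y^{-n}\big).
\]
Since $n!\le C^n\pi^{-1}$, we obtain \eqref{wb}. For \eqref{Tb} we argue in the same way in the norm $\|\cdot\|_W$, using \eqref{Wiener} and $\sum_{\rm orderings}\prod_{j=1}^n\tau_j^{-1}=\pi^{-1}$. The last claim follows from \eqref{simplex}.
\end{proof}

A \emph{test function} is a product $f=\prod_jf_j(k_j)$, where each $f_j$ is smooth in $\om$, with bounded derivatives and compact support in $\om>0$. We write $X(f)=\int\bar fX\,dk_I$. As functions of the radial variable $\om_I$, both $\cT_I$ and $\tilde\cT_I$ are holomorphic below the real axis, with polynomial growth towards it. Hence they have distributional boundary values $\cT_I,\tilde\cT_I$, and $\cT^\theta_I(f)$, $\tilde\cT^\theta_I(f)$ are norm continuous up to real $\theta$. Moreover,
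\begin{equation}\label{causal}
\cT_I(f_t)\to0,\quad\tilde\cT_I(f_t)\to0\qquad\text{as }t\to-\infty,\quad I\ne\emptyset .
\end{equation}
These are standard facts on boundary values and their wave front sets \cite[Sections 3.1, 8.1]{Ho}.

Let $a_-(k)$ be the incoming annihilation operator on $\Ran P$. Its properties are listed in the Supplement.

\begin{theorem}\label{fact}
On $\Ran P$, as distributions in the region $\om_I<2\Lambda$,
\begin{equation}\label{F}
a(k_I)=\sum_{M\subset I}\cT_{I\setminus M}\,a_-(k_M),\qquad\cT_I=\sum_{M\subset I}(-1)^{|M|}a(k_{I\setminus M})\,a_-(k_M).
\end{equation}
\end{theorem}
\begin{proof}
The two identities are equivalent by inclusion--exclusion. Let $X_I$ be the right side of the second. By \eqref{pull} and $(H+\om)a_-(k)=a_-(k)H$,
\[
(H+\om_I)X_I-X_IH=-\sum_{B\subset I}J_BX_{I\setminus B}.
\]
The $\cT_I$ obey the same equations, because $(H+\om_I-E)T_I(E)=-\sum_BJ_BT_{I\setminus B}(E)$ for $I\neq\emptyset$. Also $X_\emptyset=\cT_\emptyset=P$. By induction on $|I|$, the difference $X_I-\cT_I$ solves the homogeneous equation. So $e^{itH}(X_I-\cT_I)(f_t)e^{-itH}$ does not depend on $t$. As $t\to-\infty$, the first term tends to $\sum_M(-1)^{|M|}a_-(f)=0$. The second tends to zero by \eqref{causal}.
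\end{proof}

We also need the opposite direction. Let $\mathcal D$ be the span of the vectors $\varphi\otimes a^*(f_1)\cdots a^*(f_l)\Omega$. Here $\varphi$ is a polynomial times $e^{-x^2/2}$, and each $f_j$ is a power $\om^p$, $p\in\mathbb N_0$, times $e^{-\om^2}$ times a bounded function of direction and polarization. For small complex $\theta$ the space $U_\theta\mathcal D$ is dense in $\cH$. Fix smooth functions $h_1,h_2$ with $h_1=1$ on $(-\infty,\nu']$, $h_2=1$ near $\operatorname{supp}h_1$ and $\operatorname{supp}h_2\subset(-\infty,\lambda)$. We take the margins comparable to $\lambda-\nu'$.

\begin{proposition}\label{direct}
Let $\psi\in\mathcal D$ and $\xi=h_2(H)\psi$. For real $\theta$, the function $h_1(H+\om_I)a^\theta_-(k_I)\xi$ is, on test functions, the boundary value of an $L^2$-valued holomorphic function in the interior of $\DD_{\theta_1}$ with norm at most $C_\psi^{n+1}\vt^{-n}$.
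\end{proposition}
\begin{proof}
Fix $E_1$ and consider those $k_I$ for which $h_2=1$ on $(-\infty,E_1+\om_I]$. Put $X_I=\sum_M\tilde\cT_{I\setminus M}a(k_M)$. We have $\tilde T_I(E)(H-E-\om_I)=-\sum_B\tilde T_{I\setminus B}(E)J_B$ for $I\ne\emptyset$. Together with \eqref{pull}, this gives $X_IH=(H+\om_I)X_I$. On $\Ran P$ we conclude from \eqref{causal} that
\[
X_I(f)=e^{itH}X_I(f_t)e^{-itH}\to P_{E_1}a_-(f)\qquad(t\to-\infty).
\]
The intertwining relation also gives $X_IR(z)\psi=R(z-\om_I)X_I\psi$. By \eqref{high} and the Helffer--Sj\"ostrand formula, $X_Ih_2(H)\psi=h_2(H+\om_I)X_I\psi=X_I\psi$. Hence $P_{E_1}a_-(k_I)\xi=X_I\psi$.

Choose $E_1$, locally in $k_I$, so that $h_1(H+\om_I)P_{E_1}=h_1(H+\om_I)$. The required function is then $h_1(H+\om_I)\sum_M\tilde\cT^\theta_{I\setminus M}a^\theta(k_M)\psi$, and Lemma \ref{master} bounds it.
\end{proof}

The results of this section and of Sections \ref{s5} and \ref{s6} have outgoing versions with the same proofs. In them $t\to+\infty$, and $\theta$ lies in the lower half-disc.

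\section{The Resolvent of $H_\theta$ on and above the Real Axis}\label{s4}

\begin{theorem}\label{R1}
Let $\theta\in\DD_{\theta_1}$ with $\vt>0$. If $\rRe z\le\lambda$ and $\rIm z>0$, then $z\notin\spec H_\theta$ and
\[
\|R_\theta(z)\|_{\cH^{-1}_\beta\to\cH^1_\beta}\le C_\vt\big(1+(\rIm z)^{-1}\big),\qquad|\beta|\le\beta_0 .
\]
\end{theorem}
\begin{proof}
Apply \eqref{pull} and its adjoint repeatedly to $\la a(k_{I'})R(z)a^*(k_I)\ra_\Omega$. Each photon either passes through freely or enters a chain \eqref{chain}. This puts the resolvent in the generalized normal form of \cite{BFS1}. For real $\theta$ it reads
\[
QR_\theta(z)Q=\sum_{m,n}\frac1{m!\,n!}\,Q\int a^*(k_{I'})\,U_{p\theta}\big\la w^\theta(\zeta;k_{I'},k_I)\big\ra_\Omega\Big|_{\zeta=z-e^{-\theta}H_f}U_{p\theta}^{-1}\,a(k_I)\,dk\ Q,
\]
with $|I'|=m$ and $|I|=n$. The operators $Q_pU_{p\theta}$ and $e^{\beta_0\la x\ra}U_{p\theta}^{-1}Q_p$ are bounded and holomorphic near $\theta=0$. By the Schwarz inequality, \eqref{simplex} and \eqref{wb}, the $(m,n)$ term has norm at most
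\[
y^{-1}C^{m+n+1}(y+\vt)^{-m-n}(m!\,n!)^{-1/2}\qquad\text{on }\DD_{\theta_1}.
\]
So the series has regular matrix elements, and its sum is bounded by $C_\vt y^{-1}$. Insert it in the last expression in \eqref{RK}. The resulting operator inverts $H_\theta-z$ for real $\theta$, and hence for all $\theta\in\DD_{\theta_1}$.
\end{proof}

\begin{theorem}\label{R2}
Let $\theta=i\vt$, $0<\vt\le\theta_1$, and $E<\lambda$. For all sufficiently small real $\sigma\ne0$ we have $E+\sigma\notin\spec H_\theta$ and $\|R_\theta(E+\sigma)\|\le C|\sigma|^{-1}$.
\end{theorem}
\begin{proof}
By Theorem \ref{R1}, real points of the spectrum are boundary points, hence approximate eigenvalues. So if the claim fails, there are a sequence $\sigma\to0$ and unit vectors $\psi_0$ with $(H_\theta-E-\sigma)\psi_0=o(\sigma)$. Put
\[
\psi_1=\mu K_\theta(E+\sigma)Q\psi_0,\qquad s=\sigma-i|\sigma|,\qquad D=sR_\theta(E+i|\sigma|),\qquad\psi=D^2\psi_1 .
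\]
By Theorem \ref{R1}, the vectors $\psi_1,D\psi_1,\psi$ are bounded in $\cH^1_{\beta_0}$. Moreover $\psi=\psi_0+o(1)$ and $(H_\theta-E-\sigma)\psi=o(\sigma)$. Let $\kappa=|\sigma|^{3/4}$. Let $\hat\psi\in\cH\otimes\cF$ be obtained from $\psi$ by moving the photons with $\om\le\kappa$ to the second factor. Denote their energy by $L$.

\emph{Step 1.} We show that $\hat\psi$ is tight in the first factor, by an argument modelled on \cite{Ge}. Let $J_\theta(k)=[a(k),H_\theta]-e^{-\theta}\om a(k)$ and $R_k=R_\theta(E+i|\sigma|-e^{-\theta}\om)$. Then
\[
a(k)\psi=s^2R_k^2a(k)\psi_1-sR_k^2J_\theta(k)D\psi_1-R_kJ_\theta(k)\psi .
\]
We have $\|R_k\|\le C(1+\om^{-1})$ and $\|J_\theta(k)\|_{\cH^1_{\beta_0}\to\cH}\le C\om^{1/2}\la\om\ra^{-4}$. In $L^2(\om>\kappa)$ the first two terms are $O(\sigma^2\kappa^{-5/2})$ and $O(\sigma/\kappa)$, so they tend to zero. Thus $a(k)\psi=T(k)\psi+o(1)$ in $L^2(\om>\kappa)$, where
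\[
T(k)=-R_\theta(E-e^{-\theta}\om)J_\theta(k)
\]
is a fixed, square integrable function with values in the operators $\cH^1_{\beta_0}\to\cH$.

Consequently $N_f$ has bounded expectation in the first factor of $\hat\psi$. Approximating $T$ by simple functions, we find a finite rank one-photon projection $q$ for which $d\Gamma(1-q)$ eventually has arbitrarily small expectation. The particle variables are controlled by the bound in $\cH^1_{\beta_0}$. Hence a fixed finite rank projection on $\cH$ retains half of the norm of $\hat\psi$.

\emph{Step 2.} We obtain a contradiction by showing that the partial scalar product $\la\eta|\hat\psi\ra\in\cF$ tends to zero for every $\eta\in\cH$. By \eqref{soft} and $\kappa^{3/2}=o(\sigma)$,
\begin{equation}\label{approx}
(H_\theta+e^{-\theta}L-E-\sigma)\hat\psi=o(\sigma)\quad\text{in }\cH^{-1}\otimes\cF
\end{equation}
on every bounded spectral subspace of $L$. By Theorem \ref{R1}, $H_\theta+e^{-\theta}L-E-\sigma$ is uniformly invertible on $L\ge L_0>0$. Since $L$ has bounded expectation, $\one(L\ge L_0)\hat\psi\to0$ for every $L_0>0$. Now \eqref{approx} gives the claim for $\eta\in\Ran(H_\theta-E)^*$.

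For $\eta\in\ker(H_\theta-E)^*$ it gives $(e^{-\theta}L-\sigma)\one(L\le1)\la\eta|\hat\psi\ra=o(\sigma)$. As $|e^{-\theta}L-\sigma|\ge|\sigma|\sin\vt$, the claim follows again. Finally, Theorem \ref{R1} and the mean ergodic theorem show that this kernel and this range span a dense subspace.
\end{proof}

\section{Completeness of the Scattering States}\label{s5}

\begin{theorem}\label{AC}
$\Ran\one(H<\lambda)\subset\Ran W_\pm$.
\end{theorem}
\begin{proof}
Suppose that $\cL=\Ran\one(H<\lambda)\cap\ker W_-^*$ is not zero. This space is invariant under $H$ and $a_-(k)$, and it contains no eigenvector of $H$. Let $E=\inf\spec(H|_\cL)$ and $\cL_\sigma=P_{E+\sigma}\cL$, for $\sigma\le\sigma_0$ with $\sigma_0>0$ small. Then $a_-(k)\cL_\sigma\subset\cL_{\sigma-\om}$, which is zero for $\om>\sigma$. We will remove the incoming photons from a vector of $\cL_{\sigma_0}$ and show that the remaining scattered wave vanishes.

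\emph{Step 1. The scattered wave.} For $0\le\beta\le\beta_0$ and a large constant $A$, let $\cS_\beta$ be the space with the norm
\[
\sup_{n\ge0}\ \operatorname*{ess\,sup}_{k_I\in\Delta_n}\ (n!A^n)^{-1}\pi_I^{1/2}\,\|e^{-\beta\la x\ra}a(k_I)\eta\| .
\]
Its antidual $\cS'_\beta$ contains $\cH_\beta$. For $\xi\in\cL_{\sigma_0}$ define $\Xi\xi\in\cS_0'$ by
\begin{equation}\label{Xi}
\la\eta,\Xi\xi\ra=\sum_n\frac{(-1)^n}{n!}\int\la a(k_I)\eta,a_-(k_I)\xi\ra\,dk_I .
\end{equation}
By \eqref{simplex} and \eqref{energy}, the $n$-th term is $O((CA)^nn!^{-1/2})$. The same bound defines $U_\theta\Xi$ for small real $\theta$.

Replace $\eta$ by $H\eta$ in \eqref{Xi}. Use \eqref{pull}, with its last sum written as $\sum_ja(k_{I\setminus j})J_{\{j\}}-\sum_{i<j}a(k_{I\setminus\{i,j\}})J_{\{i,j\}}$. We find that $X=U_\theta\Xi$ is a weak solution of
\begin{equation}\label{Volt}
H_\theta X=XH-\cV_\theta X,\qquad\cV_\theta X=\sum_{|B|=1,2}\frac1{|B|!}\int U_\theta J_B^*U_\theta^{-1}\,X\,a_-(k_B)\,dk_B .
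\end{equation}

\emph{Step 2. Reduction to $QX$.} Let $K=K_\theta(E)$, with $\theta$ complex. Since $a(k)Q^s=Q^{s+\om}a(k)$, pulling $a(k_I)$ through $K^*$ produces chains of the bounded resolvents \eqref{K}. There are at most $2^ll!$ chains involving $l$ given photons, and each photon contributes $C\om^{-1/2}$. For large $A$ we have $\sum_l\binom nl\,l!\,C^l(n-l)!A^{n-l}\le2n!A^n$. So $K^*$ is bounded on $\cS_\beta$, even when the $\cH^1$ norm is used on the image. The projection $Q$ is bounded on $\cS_\beta$ as well.

Let $\mathcal Y_\beta$ be either $\cH_\beta$ or $\cS'_\beta$. By the last bound and \eqref{G},
\[
\|KU_\theta J_B^*U_\theta^{-1}\|_{\mathcal Y_{\beta+\om_B}\to\mathcal Y_\beta}\le C\pi_B^{-1/2}\qquad(\om_B\le\sigma_0),
\]
and no weight is lost if $\theta$ is real. Put $\cN_\theta X=K\big(X(H-E)-\cV_\theta X\big)$. By the Schwarz inequality and \eqref{energy}, $\cN_\theta$ has norm $O(\sigma_0^{1/2})$ with respect to
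\begin{equation}\label{Xnorm}
\sup_{0<\sigma\le\sigma_0}\|X\|_{\cL_\sigma\to\mathcal Y_{\beta_0-\sigma}},
\end{equation}
and it is holomorphic in $\theta$. For real $\theta$ the same bound holds on the operators $\cL_{\sigma_0}\to\cS_0'$. Testing \eqref{Volt} with $K^*\eta$, $\eta\in\cS_0$, gives $X=\mu KQX+\cN_\theta X$. Hence, for real $\theta$,
\begin{equation}\label{Neu}
U_\theta\Xi=(1-\cN_\theta)^{-1}\mu KQU_\theta\Xi .
\end{equation}

\emph{Step 3. Continuation in $\theta$.} By \eqref{F}, $QU_\theta\Xi=\Xi^Q_\theta$, where $\Xi^Q_\theta\xi$ has the $n$-photon components
\[
n!^{-1/2}\,\one_{\Delta_n}Q_pU_{p\theta}\la\Omega|\cT^\theta_I\xi .
\]
For $\vt>0$, Lemma \ref{master} shows that $\Xi^Q_\theta$ is bounded with values in $\cH_{\beta_0}$. The $L^2(\Delta_n)$ norm of $\pi_I^{1/2}\la\Omega|\cT_I^\theta\xi$ is at most $C^{n+1}\vt^{-n}\|\xi\|$ for $\vt>0$. For real $\theta$ it is at most $C^{n+1}\|\xi\|$, by \eqref{F}, \eqref{simplex} and \eqref{energy}. Lemma \ref{A1} extends the latter bound to $\DD_r$. Therefore $\Xi^Q_\theta\xi$ is regular on $\DD_r$ with values in $\cS'_{\beta_0}$.

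Define $X_\theta=(1-\cN_\theta)^{-1}\mu K\Xi^Q_\theta$. By \eqref{Neu}, $QX_\theta=\Xi^Q_\theta$ for real $\theta$, and hence on all of $\DD_r$. For $\vt>0$ it follows that $X_\theta$ is a Hilbert space valued solution of \eqref{Volt}. Its norm \eqref{Xnorm}, with $\mathcal Y=\cH$, is at most $Cm$. Here $m=\|\Xi^Q_\theta\|_{\cL_{\sigma_0}\to\cH}$, and $C$ does not depend on $\sigma_0$.

\emph{Step 4. The scattered wave vanishes.} Let $\theta=i\vt$. The weight in \eqref{Xnorm} allows us to use the bound $\om^{1/2}\la x\ra$ in \eqref{G}. This gives
\[
\|\cV_\theta X_\theta\|_{\cL_\sigma\to\cH^{-1}}\le C\sigma^{3/2}m .
\]
Let $\Delta\subset[E+\sigma/2,E+\sigma]$ be an interval of length $c\sigma$, let $E'\in\Delta$, and put $X_\Delta=X_\theta\one_\Delta(H)$. By \eqref{Volt},
\[
X_\Delta=R_\theta(E')\big(X_\Delta(H-E')-(\cV_\theta X_\theta)\one_\Delta(H)\big).
\]
For small $c$, Theorem \ref{R2} and \eqref{RK} give $\|X_\Delta\|\le\frac12\|X_\Delta\|+C\sigma^{1/2}m$. Sum over the $O(1/c)$ intervals and over $\sigma=2^{-j}\sigma_0$. Since $E$ is not an eigenvalue of $H|_\cL$, we get $m\le C\sigma_0^{1/2}m$. So $m=0$ if $\sigma_0$ is small, depending on $\vt$.

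Some $\sigma_0>0$ serves for uncountably many $\vt$. For this $\sigma_0$ we have $\Xi^Q_\theta=0$ on $\DD_r$, and then $\Xi=0$ by \eqref{Neu}. Induction on the photon number of $\eta$ in \eqref{Xi} now gives $\la\eta,\xi\ra=0$ for a dense set of $\eta$. Thus $\cL_{\sigma_0}=0$, which contradicts the definition of $E$.
\end{proof}

\section{Elimination of the High-Energy Part of a Scattering State}\label{s6}

An energy cut-off destroys dilation analyticity. We restore it by a correction which involves only energies above $\nu$, and which therefore creates no singularities in $Z$.

Let $\delta=(\nu'-\nu)/4$. Choose $0\le h\le1$ with $h=1$ on $(-\infty,\nu+3\delta]$, $h=0$ on $[\nu',\infty)$, and $\|h^{(m)}\|_\infty\le C_\gamma^mm!^{1+\gamma}$ for every $\gamma>0$. Such a function exists by the Denjoy--Carleman theorem. Let $\Pi=\{\rRe z<\nu+\delta\}$. Let $\Pi_0$ be a disc centred on the real axis, so far to the left that $H_\theta-z$ is coercive for $z\in\Pi_0$ and $|\theta|\le\theta_1$.

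On $\Ran Q$ define $F=F_\theta(z)=Q-\mu QK_\theta(z)Q$. This operator plays the role of the Feshbach--Schur map in \cite{S}. It is holomorphic for $z\in\Pi$, and $F_\theta(z)^*=F_{\bar\theta}(\bar z)$. The resolvent identity gives
\begin{equation}\label{Fid}
FQR_\theta=QK,\qquad F^{-1}=Q+\mu QR_\theta Q,\qquad F=(H_\theta-z)KQ,
\end{equation}
the first two wherever $R_\theta$ exists. We say that a sequence $(\psi_n)$ of $n$-photon vectors in $\Ran Q$ has \emph{type} $\gamma$ if $\|\psi_n\|\le C^{n+1}n!^\gamma$, uniformly in the parameters present. A sequence of negative type belongs to $\cH$.

\begin{lemma}\label{band}
For $z\in\Pi$ and $-\frac14\le\gamma<\frac14$, the operator $F$ preserves type $\gamma$. For $z\in\Pi_0$ and $\psi\in\mathcal D$, the vector $QR_\theta(z)U_\theta\psi$ has type $-\frac14$.
\end{lemma}
\begin{proof}
We use a Combes--Thomas argument. Let $N_\kappa$ count the photons with $\om\le\kappa$, and let $t\ge1$. Conjugation by $t^{\pm N_\kappa}$ leaves $Q$ invariant and changes $H_\theta$ by $O(t\kappa^{1/2})$, as in \eqref{soft}. So the conjugated operator $K$ is uniformly bounded if $\kappa=ct^{-2}$ with $c$ small. On $\Ran Q$ we have $0\le N_f-N_\kappa\le\Lambda/\kappa$. Hence the block of $F$ between photon numbers differing by $j$ has norm at most $Ct^{Ct^2-j}$. For large $j$, the choice $t^2=j/(2C)$ bounds this by $C^{j+1}j!^{-1/4}$. Summing over $j$ and using $(n+j)!\le2^{n+j}n!\,j!$ gives the first claim. The second follows in the same way, with $R_\theta$ in place of $K$.
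\end{proof}

Call $\xi\in\Ran P$ \emph{admissible} if, for every set $M$ with $m$ elements, the function
\[
\alpha_M^\theta=h(H+\om_M)\,a_-^\theta(k_M)\xi
\]
continues to $\DD_r$ in such a way that $\pi_M^{1/2}\alpha_M^\theta$ is regular in $L^2$ and $\|\alpha_M^\theta\|_{L^2}\le C^{m+1}\vt^{-m}$. Note that the argument of $h$ is not dilated.

If $\Phi\in\cA^-$, then $W_-\one(H_{as}<\lambda)\Phi$ is admissible, and $\alpha_M=0$ for large $m$. If $\psi\in\mathcal D$, then $h_2(H)\psi$ is admissible, by Proposition \ref{direct}, \eqref{energy} and Lemma \ref{A1}.

For admissible $\xi$, $z\in\Pi_0$ and $\vt>0$, define the sequence $Y=Y_\xi(z,\theta)$ by
\begin{equation}\label{Y}
Y_n=n!^{-1/2}\,\one_{\Delta_n}Q_pU_{p\theta}\la\Omega|\sum_{M\subset I}\cT^\theta_{I\setminus M}\,R(z-e^{-\theta}\om_M)\,\alpha^\theta_M .
\end{equation}

\begin{proposition}\label{PY}
(a) Each $Y_n(z,\cdot)$ is regular on $\DD_{r/4}$. The sequence $Y$ has type $\gamma$ for every $\gamma>0$. It has type $-\frac12$ where $\vt$ is bounded away from zero.

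(b) For real $\theta$,
\[
Y=QU_\theta R(z)h(H)\xi+\varrho(z,\theta),
\]
where $\varrho$ is holomorphic in $z\in\Pi$ and has type $\gamma$ there, for every $\gamma>0$.

(c) If $\xi$ comes from $\Phi\in\cA^-$, then $\varrho$ is bounded in $\cH$, and $Y(z,\cdot)$ is regular with values in $\cH$.
\end{proposition}
\begin{proof}
Lemma \ref{master} gives $\|Y_n\|\le C^{n+1}\vt^{-n}n!^{-1/2}$. To compute the boundary value of \eqref{Y} on test functions, we insert the second identity in \eqref{F}. For real $\theta$ the result is
\[
Y_n=n!^{-1/2}\one_{\Delta_n}Q_pU_{p\theta}\la\Omega|\sum_{M\subset I}a^\theta(k_{I\setminus M})\,a_-^\theta(k_M)\,h_M(H)R(z)\xi,
\]
\[
h_M(E)=\sum_{M'\subset M}(-1)^{|M\setminus M'|}\,h\big(E+(1-e^{-\theta})\om_{M'}\big).
\]
Here functions of $H$ are moved through $a_-^\theta(k_M)$ by the shift $H\to H+e^{-\theta}\om_M$. The term $M=\emptyset$ is $QU_\theta R(z)h(H)\xi$. Let $\varrho$ be the rest.

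For $M\ne\emptyset$ the iterated difference $h_M$ vanishes on $E\le\nu+2\delta$. So $\varrho$ is holomorphic in $\Pi$. Moreover,
\[
|h_M|\le\min\big(2^m,\|h^{(m)}\|_\infty\pi_M\big)\le C_\gamma^m\,m!^{(1+\gamma)/2}\pi_M^{1/2}.
\]
We combine this with \eqref{energy} and $\|\la\Omega|a(k_{I\setminus M})\psi\|_{L^2}\le(n-m)!^{1/2}\|\psi\|$. This gives
\[
\|\varrho_n\|\le\sum_m\binom nm^{1/2}C_\gamma^{m+1}m!^{\gamma/2}\|\xi\|,
\]
which proves (b). Lemma \ref{A1} then gives (a).

In case (c) only boundedly many $m$ occur, and $|h_M|\le C\pi_M$. By duality, \eqref{simplex} gives
\[
\Big\|Q\int a^*(k_M)\psi(k_M)\,dk_M\Big\|\le\Lambda^{m/2}\|\pi_M^{-1/2}\psi\|_{L^2}.
\]
Together with \eqref{energy}, this shows that $\varrho$ is bounded and continuous in $\cH$. So $\sum_n\|Y_n\|^2$ converges uniformly for real $\theta$, by Dini's theorem. By \eqref{PL} it converges uniformly on $\DD_{r/4}$.
\end{proof}

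Apply Lemma \ref{A2} with $r_0=r/4$. This defines $\vt_0$ and a disc $Z'\supset Z\cup\Pi_0$, both independent of $\xi$. We obtain the following \emph{continuation principle}. Suppose that a sequence $\psi_n(z,\theta)$ is holomorphic in $z$ and has these three properties:
\begin{enumerate}
\item for $z\in\Pi_0$ it is regular on $\DD_{r/4}$ and has every positive type;
\item for $z\in\Pi_0$ and $\vt\ge r/8$ it has type $-\frac14$;
\item for real $\theta$ it extends holomorphically to $\Pi$, with every positive type.
\end{enumerate}
Then for $\theta=i\vt$, $0<\vt\le\vt_0$, it continues to a bounded holomorphic function from $Z'$ to $\cH$. Indeed, Lemma \ref{A2} applied to each component gives the type $\gamma-c\vt/4$, which is negative for small $\gamma$.

By Proposition \ref{PY}, Lemma \ref{band} and the first identity in \eqref{Fid}, the principle applies to
\begin{equation}\label{y}
y_\xi(z)=\mu F_\theta(z)Y_\xi(z,\theta).
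\end{equation}
For $\Phi\in\cA^-$ we put $y^-_\Phi=y_\xi$ with $\xi=W_-\one(H_{as}<\lambda)\Phi$. For $\Psi\in\cA^+$ we define $y^+_\Psi$ in the same way, using $W_+$ and $\bar\theta$.

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{s7}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) This follows from Theorems \ref{R1} and \ref{R2} and the compactness of $[E_0-1,\nu]$.

(ii) Let $\xi$ and $\xi'$ be the incoming and outgoing states associated with $\Phi$ and $\Psi$. Consider
\[
\mathcal C(z)=\la h(H)\xi',R(z)h(H)\xi\ra=\int\frac{h(E)^2s_{\Psi,\Phi}(E)}{E-z}\,dE .
\]
Put $Y=Y_\xi(z,\theta)$ and $Y'=Y_{\xi'}(\bar z,\bar\theta)$. For real $\theta$ and $z\in\Pi_0$, write $Y=X+\varrho$ and $Y'=X'+\varrho'$ as in Proposition \ref{PY}(b). By \eqref{RK} and \eqref{Fid},
\[
\mathcal C(z)-\mu\la Y',FY\ra=\la U_\theta h(H)\xi',KU_\theta h(H)\xi\ra-\mu\big(\la F^*X',\varrho\ra+\la\varrho',FX\ra+\la\varrho',F\varrho\ra\big).
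\]
Here $FX=QKU_\theta h(H)\xi$ and $F^*X'=QK^*U_\theta h(H)\xi'$. By Proposition \ref{PY}(c), the right side is bounded and holomorphic in $z\in\Pi$. The left side is regular in $\theta$ for $z\in\Pi_0$. By Lemma \ref{A2}, the left side at $\theta=i\vt$ continues holomorphically to $Z'$.

By \eqref{Fid} and \eqref{y}, for $z\in\Pi_0$,
\[
\mu\la Y',FY\ra=\mu^{-1}\la y^+_\Psi(\bar z),y^-_\Phi(z)\ra+\la y^+_\Psi(\bar z),R_\theta(z)y^-_\Phi(z)\ra .
\]
Hence there is a holomorphic function $c$ on $Z'$ such that
\begin{equation}\label{cont}
\mathcal C(z)=\la y^+_\Psi(\bar z),R_\theta(z)y^-_\Phi(z)\ra+c(z)
\end{equation}
on $\Pi_0$. By Theorem \ref{R1}, this identity extends to the upper half of $Z'$. By (i), its right side is holomorphic at all but finitely many real points of $Z$, and there it equals $\mathcal C(E+i0)$. Now $\mathcal C(E+i0)-\mathcal C(E-i0)=2\pi i\,s_{\Psi,\Phi}(E)$ for almost every $E<\nu$. This gives \eqref{main}, with $b_{\Psi,\Phi}=c-\mathcal C$ on $Z^-$.

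(iii) We treat the first subspace; the second is its outgoing version. It suffices to show that its closure contains $U_\theta\psi$ for every $\psi\in\mathcal D$. Let $\xi=h_2(H)\psi$, which is admissible, and put
\[
d(z)=Y_\xi(z,\theta)-QR_\theta(z)U_\theta\psi .
\]
For real $\theta$ we have $d=\varrho-QU_\theta R(z)(1-h(H))\psi$, which is holomorphic in $\Pi$. By Proposition \ref{PY} and Lemma \ref{band}, the continuation principle applies to $d$. From \eqref{Fid} we obtain, first on $\Pi_0$ and then on $Z'$,
\begin{equation}\label{modran}
y_\xi(z)=\mu QKU_\theta\psi+\mu Fd=U_\theta\psi+(H_\theta-z)K\big(\mu d-U_\theta\psi\big).
\end{equation}

By Theorem \ref{AC}, $\xi=\sum_{n\ge0}\xi_n$ with $\xi_n=W_-\Phi_n$ and $\Phi_n=\one(N_f=n)W_-^*\xi$. We have
\[
a^\theta(k_M)\Phi_n=\one(N_f=n-m)\,W_-^*a_-^\theta(k_M)\xi .
\]
So Proposition \ref{direct} and Lemma \ref{A1} show that $\Phi_n\in\cA^-$ for $n\ge1$. The same formula shows that the tails $\sum_{n>p}\xi_n$ are admissible with constants independent of $p$. Their vectors \eqref{y} are therefore uniformly bounded on $Z'$. On $\Pi_0$ they tend to zero as $p\to\infty$, by dominated convergence in \eqref{Y}. By Vitali's theorem,
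\[
y_\xi(z)=y_{\xi_0}(z)+\sum_{n\ge1}y^-_{\Phi_n}(z)\qquad\text{for all }z\in Z'.
\]

It remains to consider $\xi_0\in\cH_b$. For this vector only $M=\emptyset$ contributes to \eqref{Y}. So $Y_{\xi_0}$ is a fixed bounded operator applied to $R(z)h(H)\xi_0$, and it is holomorphic for all non-real $z$. By the last identity in \eqref{Fid}, $y_{\xi_0}(z)\in\Ran(H_\theta-z)$ for $z\in Z^-$. Together with \eqref{modran}, this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The limit in (i) follows from \eqref{main}, since $b_{\Psi,\Phi}$ and $y^\pm$ are continuous at $\epsilon$. On the domain of $H_\theta$,
\[
T(H_\theta-\epsilon)=\lim_jc_j\big(\one+(z_j-\epsilon)R_\theta(z_j)\big)=0 .
\]
Likewise $T^*(H_\theta-\epsilon)^*=0$. So the bounded form $\la\cdot,T\cdot\ra$ descends to the quotients of $\cH$ by the closures of $\Ran(H_\theta-\epsilon)^*$ and $\Ran(H_\theta-\epsilon)$. By Theorem \ref{T1}(iii), the vectors $y^+_\Psi(\bar\epsilon)$ and $y^-_\Phi(\epsilon)$ are dense in these quotients. Restricting a bounded form to dense subspaces does not change its rank.

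In case (ii), the mean ergodic theorem shows that $(\epsilon-z_j)R_\theta(z_j)$ converges strongly to a projection onto $\ker(H_\theta-\epsilon)$. Now apply (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
At $g=0$ we have $\Sigma=\inf\spec_{ess}H_p$. The choices made in Lemma \ref{ell} and \eqref{K} for $g=0$ remain valid for small $g$, and so does the choice of $\Pi_0$. Hence $r$ and $\vt_0$ are uniform.

Proposition \ref{B} provides the eigenvalue $\epsilon$ and the bound needed in Theorem \ref{T2}(ii). By Theorem \ref{R1}, $\rIm\epsilon\le0$. If $\rIm\epsilon<0$, we apply Theorem \ref{T2}(ii). If $\epsilon$ is real, then $\la\psi',R(z)\psi\ra=\la U_{\bar\theta}\psi',R_\theta(z)U_\theta\psi\ra$ has a non-zero residue at $\epsilon$ for some $\psi,\psi'\in\mathcal D$. So $\epsilon$ is an eigenvalue of $H$.
\end{proof}

\section{Appendix A. Two Lemmas on Analytic Functions}

The functions in this appendix take values in a Hilbert space. The first lemma is of Phragm\'en--Lindel\"of type. The second is a form of Bernstein's theorem on separate analyticity.

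\begin{lemma}\label{A1}
Let $u$ be holomorphic in the interior of $\DD_{r_0}$, with $\|u(\theta)\|\le A\vt^{-n}$. Let $u_0$ be continuous on $[-r_0,r_0]$. Suppose that $\la\eta,u(\theta)\ra\to\la\eta,u_0(s)\ra$ as $\theta\to s\in(-r_0,r_0)$, for all $\eta$ in a total set. Then $u$ is regular on $\DD_{r_0/4}$, and there
\begin{equation}\label{PL}
\|u(\theta)\|\le\int\|u_0(s)\|\,dm_\theta(s)+(4/r_0)^nA .
\end{equation}
The measure $m_\theta$ has mass at most one and does not depend on $u$ or $n$.
\end{lemma}
\begin{proof}
Let $\theta=s+i\vt$ with $|s|,\vt<r_0/2$. Consider the half-disc with centre $s$ and radius $r_0/2$, and the polynomial $p(\zeta)=(1-4(\zeta-s)^2/r_0^2)^n$. We have $|p|\le1$ on the diameter, $|p(\zeta)|=(4\rIm\zeta/r_0)^n$ on the arc, and $p(\theta)\ge1$. The Poisson formula for $p\,\la\eta,u\ra$, with $\eta$ in a dense subspace, gives \eqref{PL}. So $u$ is bounded and weakly continuous on $\DD_{r_0/3}$. It is then the Poisson integral of its boundary values, and hence norm continuous on $\DD_{r_0/4}$.
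\end{proof}

\begin{lemma}\label{A2}
Given $\Pi,\Pi_0,Z$ and $r_0$, there are $\vt_0,c,C>0$ and a disc $Z'\subset\Pi$, centred on the real axis and containing $Z\cup\Pi_0$, with the following property. Let $u(z,\theta)$ be defined on $(\Pi\times[-r_0,r_0])\cup(\Pi_0\times\DD_{r_0})$. Let it be holomorphic in $z$, and regular in $\theta$ for $z\in\Pi_0$. Suppose that $\|u\|\le A$ everywhere and $\|u\|\le A'\le A$ for $\vt\ge r_0/2$. Then for $0<\vt\le\vt_0$ the function $u(\cdot,i\vt)$ continues holomorphically to $Z'$, with $\|u\|\le CA(A'/A)^{c\vt}$.
\end{lemma}
\begin{proof}
A M\"obius map $\zeta(z)$ takes $\Pi$ to the unit disc and $\Pi_0$ to a disc $|\zeta|<q$. Choose $q<q'<1$ so that $Z'=\{|\zeta|<q'\}$ contains $Z$. Expand $u=\sum_ju_j(\theta)\zeta^j$. The coefficients are regular. By Cauchy's estimates they are bounded by $A$ on the diameter of $\DD_{r_0}$, by $Aq^{-j}$ on the arc, and by $A'q^{-j}$ on the part $\vt\ge r_0/2$ of the arc. Seen from $i\vt$, the arc has harmonic measure at most $C\vt$, and this part of it has harmonic measure at least $c\vt$. Since $\log\|u_j\|$ is subharmonic,
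\[
\|u_j(i\vt)\|\le A(A'/A)^{c\vt}q^{-Cj\vt}.
\]
It suffices to choose $\vt_0\le r_0/2$ with $q^{C\vt_0}>q'$.
\end{proof}

\section{Appendix B. The Resolvent near a Resonance at Small Coupling}

The existence of these resonances is due to \cite{S}. We need an operator bound for the resolvent. We derive it by Pizzo's multiscale method \cite{Pi}, which was applied to resonances in \cite{BBP}.

\begin{proposition}\label{B}
Under the assumptions of Theorem \ref{T3}, $H_\theta$ has an eigenvalue $\epsilon=e+O(g)$ with $\dim\ker(H_\theta-\epsilon)=d$, and $\|R_\theta(\epsilon-e^{-\theta}s)\|\le C/\min(s,1)$ for all $s>0$.
\end{proposition}
\begin{proof}
We may assume $g\ne0$. Let $\kappa_n=2^{-n}|g|^{2/3}$. Let $H_n$ be the restriction of $H_\theta^{\kappa_n}$ to the states without photons of frequency $\om\le\kappa_n$, and let $H_{-1}=U_{p\theta}H_pU_{p\theta}^{-1}$. We prove by induction that $H_n$ has an isolated eigenvalue $\epsilon_n$, with a Riesz projection $p_n$ of rank $d$, such that $H_np_n=\epsilon_np_n$ and
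\[
\|(H_n-\epsilon_n+e^{-\theta}s)^{-1}\|\le\frac{A_n}{\min(s,1)},\qquad\|(H_n-\epsilon_n)^{-1}(1-p_n)\|\le\frac{2A}{\kappa_n},\qquad A_n\le A:=A_{-1}+1 .
\]
For $n=-1$ and small $g$ this holds with $\epsilon_{-1}=e$. Here we use Theorem \ref{R1} at $g=0$ and the invariance of discrete eigenvalues under dilation. The first bound implies $\|p_n\|\le A_n$.

Let $\kappa=\kappa_{n+1}$. Write $H_{n+1}=H_n+e^{-\theta}L+I_n$, where $L$ is the energy of the added modes, so that $\spec L\subset\{0\}\cup[\kappa,\infty)$. Let $R$ be the resolvent of $H_n+e^{-\theta}L$, and $R'$ that of $H_{n+1}$. Then $R$ obeys the first bound above, and its reduced resolvent at $\epsilon_n$ is bounded by $A/\kappa$.

The perturbation $I_n$ obeys the estimates \eqref{soft}. For $n=-1$ this is because it is $O(g)=O(\kappa^{3/2})$. The identity $R=K+\mu RQK$, with the corresponding operator $K$, gives $\|RI_n\|_{\cH^1\to\cH^1}\le C(\kappa^{1/2}+\kappa^{3/2}\|R\|)$. Whenever this is small, the Neumann series gives
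\begin{equation}\label{step}
\|R'-R\|\le C\big(\kappa^{1/2}+\kappa^{3/2}\|R\|\big)(1+\|R\|).
\end{equation}

On the circle $|z-\epsilon_n|=\kappa/(4A)$ the right side is $O(\kappa^{-1/2})$. Cauchy's formula gives a Riesz projection $p_{n+1}=p_n\otimes P_\Omega+O(\kappa^{1/2})$, where $P_\Omega$ projects onto the vacuum of the added modes. On its range $H_{n+1}$ is a scalar $\epsilon_{n+1}=\epsilon_n+O(\kappa^{3/2})$; if $d>1$, this is Schur's lemma. The regular parts of $R$ and $R'$ differ by $O(\kappa^{-1/2})$ in the disc of half the radius. This proves the second bound for $n+1$.

For $s\ge\kappa^{5/4}$, \eqref{step} proves the first bound with $A_{n+1}=A_n+C\kappa^{1/4}$. For $s\le\kappa^{5/4}$ it follows from $\|R'\|\le\|p_{n+1}\|/s+C/\kappa$. For small $g$ we have $C\sum_n\kappa_n^{1/4}\le1$, and the induction closes.

Let $\epsilon=\lim\epsilon_n$ and $p=\lim p_n\otimes P_\Omega$, a projection of rank $d$. The operators $H_\theta^{\kappa_n}$ obey the first bound, and they converge to $H_\theta$ by \eqref{soft}. This gives the bound on $R_\theta$. Finally, take $z=\epsilon-e^{-\theta}\kappa_n^{5/4}$ and compare $H_\theta$ with $H_\theta^{\kappa_n}$ as in \eqref{step}. On vectors without photons near $\om=0$ we find $(\epsilon-z)R_\theta(z)\to p$. By the mean ergodic theorem, $\Ran p=\ker(H_\theta-\epsilon)$.
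\end{proof}

\section{Supplement: Asymptotic Fields}

The facts collected here are standard \cite{FGS1,GZ}. We recall why they hold under our assumptions below $\Sigma$.

All multiple commutators of $H$ with $H_f$ are bounded from $\cH^1$ to $\cH^{-1}$. Hence, for bounded non-real $z$,
\begin{equation}\label{high}
\|(H_f+1)^nR(z)(H_f+1)^{-n}\|_{\cH^{-1}\to\cH^1}\le C_n|\rIm z|^{-n-1}.
\end{equation}
Writing $P=R(i)^l(H-i)^lP$, we see that $H_f^nP$ maps into $\cH^1$. By exponential decay and the Schwarz inequality, so does $\la x\ra^2H_f^nP$. For a test function $f$, integration by parts in $\om$ shows that the scalar products of $f_t$ with $G_x$, $\nabla_xG_x$ and $\tilde G_x$ are $O(\la x\ra^2t^{-2})$. Cook's method now gives the limits of
\[
e^{itH}a^\#(f_{1,t})\cdots a^\#(f_{n,t})e^{-itH}P\qquad\text{as }t\to\pm\infty .
\]
This defines \eqref{wave} and the operators $a_\pm(f)$. The latter lower the energy, so they preserve $\Ran P$, and the limit of a product of annihilation operators is the product of the limits.

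Since $\la H_f\ra$ is bounded along the evolution, $a_\pm(k)\xi$ is a function in $L^2(\om\,dk;\cH)$ for $\xi\in\Ran P$. Iterating this bound gives
\begin{equation}\label{energy}
\int\pi_I\|a_\pm(k_I)\xi\|^2dk_I\le C^n\|\xi\|^2 .
\end{equation}
For an eigenvector $u$, the Riemann--Lebesgue lemma gives $a(f_t)u\to0$. Hence $W_\pm$ are isometries. The definitions give
\[
HW_\pm=W_\pm H_{as},\qquad(H+\om)a_\pm(k)=a_\pm(k)H,\qquad W_\pm^*a_\pm(k)=a(k)W_\pm^*,
\]
the last two on $\Ran P$. Finally, $\sup_x|\la f_t,\ell_x\ra|\to0$. So \eqref{gauge} carries the wave operators of $H^{SM}$ to those of $H$, and the two scattering operators coincide once the bound states are identified.

\end{document}
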